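\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{untheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ff}{\mathbf f}
\newcommand{\UU}{\mathbf U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\rb}{\overline\rho}
\newcommand{\len}{\ell_{\OO}}
\DeclareMathOperator{\GL}{GL}
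\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Level lowering and endomorphisms of Hecke modules]{Quantitative level lowering and endomorphisms of quaternionic Hecke modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Ribet--Takahashi formula for the cohomological congruence modules of a Hilbert newform at every non-Eisenstein prime $p$, in every cohomological weight, and for every discriminant made of Steinberg places. In weight two these places may divide $p$. In weight two we also show, under the Taylor--Wiles hypothesis and a local condition at $p$, that the Hecke algebra is the full endomorphism ring of the quaternionic Hecke module, with no minimality assumption on the level. The cohomological and ring-theoretic congruence modules therefore agree for all such discriminants. This extends theorems of Moakher and of Manning.
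\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A semistable elliptic curve over $\QQ$ is parametrized by several Shimura curves. Ribet and Takahashi \cite{RT,Tak} showed that, away from Eisenstein primes, the degrees of the optimal parametrizations differ by products of Tamagawa factors. Pollack and Weston \cite{PW} conjectured the analogous formula for congruence numbers and proved it under a ramification hypothesis; see also \cite{KO}. This hypothesis keeps out of the discriminant the \emph{trivial} primes, where the residual representation is locally scalar. At such primes multiplicity one fails, and the congruence module of the Hecke algebra could be larger than that of cohomology. Manning \cite{Man} excluded this at minimal level by showing that the Hecke algebra is the full endomorphism ring of the Hecke module. Both congruence modules were studied further in \cite{BKM1,BKM2,IKM}.

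Let $F$ be a totally real field, $p$ a prime, and $\OO$ a sufficiently large $p$-adic coefficient ring with uniformizer $\varpi$. Let $\ff$ be a cuspidal Hilbert newform of cohomological weight and level $\fn$, with Galois representation $\rho_\ff\colon G_F\to\GL_2(\OO)$. \emph{We assume throughout that the reduction $\rb$ of $\rho_\ff$ is absolutely irreducible.}

Let $\cS$ be the set of places where $\ff$ is Steinberg, meaning an unramified twist of the Steinberg representation. Places above $p$ are included in $\cS$ only if $\ff$ has parallel weight two. For $v\in\cS$ prime to $p$, let $c_v$ be the largest $n$ such that $\rho_\ff\bmod\varpi^n$ is unramified at $v$. For $v\mid p$ the integer $c_v$ is defined by Kummer theory in \S\ref{s:mono}. For an elliptic curve with minimal discriminant $\Delta$, both definitions give $\ord_\varpi(\ord_v\Delta)$.

A subset $Q\subseteq\cS$ determines a Shimura set or Shimura curve of discriminant $Q$, and hence a localized Hecke module $M_Q(U)$ at each level $U$. At the level of $\ff$ we write $M_Q$ for this module and $\TT^Q$ for its Hecke algebra; see \S\ref{s:setting} and \S\ref{s:level}. We denote congruence modules at $\ff$ by $\Psi$, and abbreviate $Q\cup\{v\}$ to $Qv$. The closest earlier result is due to Moakher.

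\begin{untheorem}[{\cite[Theorem 2]{Moa}}]
Suppose that $\ff$ has parallel weight two, and that $p$ is odd, unramified in $F$ and prime to $\fn$. Suppose that $\rb$ has no vexing places and that its image contains a conjugate of $\SL_2(\mathbb F_p)$. Let $Q\subseteq\cS$ contain at least one non-trivial place, and at least two if $[F:\QQ]$ is odd. Then
\begin{equation}\label{e:main}
\Psi(\TT^Q)\cong\Psi(M_Q),\qquad \len\Psi(M_Q)=\len\Psi(M_{Qv})+c_v\quad\text{for }v\in\cS\setminus Q.
\end{equation}
\end{untheorem}

Our first theorem shows that the cohomological formula needs none of these hypotheses. The prime $p$ may be $2$, may ramify in $F$, and may divide the level.

\begin{mainthm}\label{A}
Let $U$ be a small level with $U_v=\Gamma_0(v)$ for $v\in\cS$, and let $r\ge1$ be the multiplicity of $\ff$ at level $U$. For every $Q\subseteq\cS$ and $v\in\cS\setminus Q$,
\[
\Psi(M_{Qv}(U))\cong\varpi^{c_v}\Psi(M_Q(U)),\qquad \len\Psi(M_Q(U))=\len\Psi(M_{Qv}(U))+rc_v.
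\]
\end{mainthm}

The second theorem determines the endomorphism ring, and with it the ring-theoretic congruence module.

\begin{mainthm}\label{B}
Suppose that $\ff$ has parallel weight two, that $p$ is odd, and that the following hold.
\begin{enumerate}
\item[(a)] The restriction $\rb|_{G_{F(\zeta_p)}}$ is absolutely irreducible. If $p=5$ and the projective image of $\rb$ is $\mathrm{PGL}_2(\mathbb F_5)$, the field cut out by the projective representation does not contain $\zeta_5$.
\item[(b)] For each $w\mid p$, either $\ff$ is Steinberg at $w$, or $w\nmid\fn$ and $\ff$ is ordinary at $w$, or $w\nmid\fn$ and $e(w/p)\le p-1$.
\end{enumerate}
Then, for every $Q\subseteq\cS$,
\[
\TT^Q=\End_{\TT^Q}(M_Q),
\]
and \eqref{e:main} holds. In particular $\len\Psi(\TT^Q)=\len\Psi(\TT^{Qv})+c_v$ for all $v\in\cS\setminus Q$.
\end{mainthm}

For unramified $p\ge5$ this gives the Hilbert analogue of the Pollack--Weston conjecture, with irreducibility as the only hypothesis on $\rb$.

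\begin{maincor}\label{C}
If $\ff$ has parallel weight two and $p\ge5$ is unramified in $F$ and prime to $\fn$, then the conclusions of Theorem \ref{B} hold for every $Q\subseteq\cS$.
\end{maincor}

\begin{remark}
In Theorem \ref{B} every place of $Q$ may be trivial, and $Q$ may contain places above $p$. The representation $\rb$ may also be scalar at an ordinary place above $p$, in which case no $\TT^Q$ is Gorenstein (Remark \ref{r:gor}). We do not know whether Theorem \ref{B} holds for $p=2$, without (a), or at non-ordinary places with $e(w/p)\ge p$. In those cases we prove only Theorem \ref{A}.
\end{remark}

\subsection*{Strategy of the proof}
Let $\fa_v$ be the ideal of the Hecke algebra generated by the entries of the monodromy operator at $v$. The central step is Theorem \ref{LL}: the $v$-new submodule of $M_Q(U)$ is exactly $\fa_vM_Q(U)$. As in Ribet's level lowering \cite{Rib} and in \cite{RT,Hel}, we introduce an auxiliary non-trivial place $t$ and move $v$ and $t$ into the discriminant in both orders. We compare whole Hecke modules, so $\ff$ need not be Steinberg at $t$. Theorem \ref{A} follows by linear algebra.

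For Theorem \ref{B} we show that the dualizing module of the Hecke algebra is a quotient of a power of $M_Q$. Unlike freeness, this property survives when places are added to the discriminant. We establish it at minimal level by Manning's self-duality argument \cite{Man}, with purity in place of a class group computation, on resolutions of the kind used by Kisin \cite{Kis} and Snowden \cite{Sno}. We pass to non-minimal level using the level-raising computations of Wiles and Diamond \cite{Wil,Dia}. The link between saturation of Hecke algebras and congruence modules appears in \cite{ARS}.

\subsection*{Notation}
We write $E$ and $k$ for the fraction field and residue field of $\OO$, and enlarge $\OO$ when necessary. For a finite place $w$, the symbols $\OO_w$, $\varpi_w$, $q_w$, $G_w$, $I_w$ have their usual meanings, and $\Frob_w$ is a lift of arithmetic Frobenius. The cyclotomic character is $\epsilon$. We put $M^*=\Hom_\OO(M,\OO)$, and $M[J]$ denotes the submodule killed by $J$. A submodule is \emph{saturated} if the quotient is $\OO$-torsion free. If $M$ is finite free over $\OO$ and $e$ is an idempotent acting on $M[1/p]$, we put
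\[
M^e=M\cap eM,\qquad M_e=eM.
\]

\section{Shimura curves and spaces of quaternionic forms}

\subsection{Setting}\label{s:setting}
For a finite set $Q$ of finite places, let $D_Q$ be the quaternion algebra whose finite ramified places are those of $Q$, and which is ramified at all real places or at all but a fixed one. We call $Q$ \emph{definite} or \emph{indefinite} accordingly. A level is an open subgroup $U=\prod U_w$ of $\GL_2(\widehat\OO_F)$. We regard it as a level for $D_Q$ by using the maximal compact subgroup at each $w\in Q$. It is \emph{small} if $U_a$ is contained in the group $\Gamma^1_1(a)$ of matrices that are upper unipotent modulo $a$, for a place $a\nmid p\fn$ outside $Q$ with $q_a>4^{[F:\QQ]}$. Levels are small until \S\ref{s:level}, and the places at which we vary the level are different from $a$.

Let $L$ be a $U$-stable lattice in the algebraic representation attached to the weight of $\ff$. For later use we allow $L$ to be tensored with a smooth representation of $U$. We require $U\cap F^\times$ to act trivially on $L$, and likewise $U_w$ whenever $w$ lies in $Q$ or the level at $w$ is being varied. Let $\cL$ be the associated local system. We write $H_Q(U)$ for $H^0(Y_Q(U),\cL)$ or $H^1(X_Q(U)_{\overline F},\cL)$, where $Y_Q(U)$ is the Shimura set and $X_Q(U)$ the Shimura curve.

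Each argument involves finitely many of these groups. Let $\TT$ be the algebra generated on their sum by $T_w$ and $S_w$ for almost all $w$, localized at the maximal ideal $\fm$ of $\rb$. The cohomology of a Shimura curve in degrees $0$ and $2$, and the contribution of any cusps, vanish at $\fm$, also modulo $\varpi$. Hence $H_Q(U)_\fm$ is $\OO$-free and is exact as a functor of $L$. Its dual is the corresponding group for $L^*$ and $\rb^\vee(1)$.

By \cite{Car86,Car94} there is a representation $\rho$ of $G_F$ on $V=\TT^2$ such that $\rho(\Frob_w)$ has characteristic polynomial $X^2-T_wX+q_wS_w$ for almost all $w$. For indefinite $Q$ there is a decomposition
\[
H_Q(U)_\fm=V(-1)\otimes_\TT M_Q(U).
\]
For definite $Q$ we put $M_Q(U)=H_Q(U)_\fm$. From now on we suppress Tate twists. If $e_\ff\in\TT[1/p]$ is the idempotent of $\ff$, the congruence module of an $\OO$-free Hecke module $M$ is $\Psi(M)=M_{e_\ff}/M^{e_\ff}$.

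If $v\in\cS$ divides $p$ and $U_v\supseteq\Gamma_0(v)$, we also adjoin $T_v$ to $\TT$ and localize at its residual eigenvalue on $\ff$. At Iwahori level $T_v$ means the integral central operator $\UU_v+q_vS_v\UU_v^{-1}$. For $v\in Q$ the operator $\UU_v$ is given by a uniformizer of $D_{Q,v}$, and the same formula applies. Since $T_v$ already lies in $\TT[1/p]$, all Hecke maps below commute with it. After this localization every form is ordinary at $v$.

\subsection{Monodromy}\label{s:mono}
Call $v\notin Q$ \emph{admissible} if $U_v=\Gamma_0(v)$ and either $v\nmid p$, or $v\in\cS$ and $L=\OO$. We attach to $v$ an element $\nu_v\in\ZZ_p[[I_v]]$. For $v\nmid p$ it is $\sigma_v-1$, where $\sigma_v$ generates the $\ZZ_p$-quotient of $I_v$. For any $v$, Kummer theory gives a map
\[
\val\colon Z^1(I_v,\mu_{p^\infty})\longrightarrow (F_v^{\rm nr})^\times\otimes\QQ_p/\ZZ_p\longrightarrow\QQ_p/\ZZ_p.
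\]
For $v\mid p$, identify $\mu_{p^\infty}$ with $\QQ_p/\ZZ_p$ as a group, and extend $\val$ to a functional on all continuous functions $I_v\to\QQ_p/\ZZ_p$ that kills the constants. By Pontryagin duality this functional is an element $\nu_v$. It kills $\epsilon$ too, because $\epsilon-1$ is a coboundary. In both cases, with a suitable identification,
\[
\text{a representation }\begin{pmatrix}\epsilon&c\\0&1\end{pmatrix}\text{ of }I_v\text{ sends }\nu_v\text{ to }\begin{pmatrix}0&\val(c)\\0&0\end{pmatrix}.
\]

Put $N_v=\rho(\nu_v)$, and let $\fa_v\subseteq\TT$ be the ideal generated by its entries. The matrix $N_v$ has trace and determinant zero. By local-global compatibility it is non-zero exactly on the forms that are Steinberg at $v$. Let $e_v\in\TT[1/p]$ be the idempotent of these forms. For $v\in\cS$, the image of $\fa_v$ under the eigenvalue map of $\ff$ is $(\varpi^{c_v})$. For $v\mid p$ this is the definition of $c_v$.

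\subsection{Integral models}
Let $v$ be admissible, and put $\overline U=U^v\GL_2(\OO_v)$. We use two regular semistable models at $v$; see \cite[Theorems 4.3 and 4.5]{Tho} and \cite[\S\S5.2--5.3]{Moa}. Write $X_s$ for the geometric special fibre and $\widetilde X$ for its normalization.
\begin{enumerate}
\item[(I)] Let $Q$ be indefinite and $X=X_Q(U)$. Then $\widetilde X$ consists of two copies of the smooth special fibre of $X_Q(\overline U)$, and the set of nodes is $Y_{Qv}(U)$.
\item[(II)] Let $Q$ be definite and $X=X_{Qv}(U)$. Then $\widetilde X$ consists of projective lines indexed by two copies of $Y_Q(\overline U)$. The set of nodes is $Y_Q(U)$, and incidence is given by the two degeneracy maps.
\end{enumerate}
These descriptions are equivariant away from $v$. For $v\nmid p$, the theory of vanishing cycles \cite{SGA7,Raj} gives exact sequences, with $z$ running over the nodes,
\begin{gather}
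H^0(\widetilde X,\cL)\to\textstyle\bigoplus_z\cL_z\to H^1(X_s,\cL)\to H^1(\widetilde X,\cL)\to0,\label{e:van1}\\
0\to H^1(X_s,\cL)\to H^1(X_{\overline F},\cL)\to\textstyle\bigoplus_z\cL_z\to H^2(\widetilde X,\cL).\label{e:van2}
\end{gather}
The same holds for $\cL/\varpi$. By the Picard--Lefschetz formula, $N_v$ is a unit multiple of the composite $H^1(X_{\overline F},\cL)\to\bigoplus_z\cL_z\to H^1(X_{\overline F},\cL)$.

Call a place $t\nmid p$ \emph{auxiliary} if all the data are unramified at $t$ and $\rb(\Frob_t)$ is non-scalar with eigenvalues $\alpha$ and $q_t\alpha$ for some $\alpha$. There are infinitely many such places. For odd $p$, apply Chebotarev's theorem to a complex conjugation. For $p=2$, the image of $\rb$ has even order, since a group of odd order has no absolutely irreducible representation of dimension two in characteristic two. An element of order two is then a non-trivial unipotent matrix.

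We need Ihara's lemma in the following generality. The idea of reducing to the definite case at an auxiliary place is used in \cite{SZ,MS}.

\begin{lemma}\label{ihara}
For $w\notin Q$, no non-zero vector of $\varinjlim_{U_w}M_Q(U)/\varpi$ is fixed by $\SL_2(F_w)$. Here we do not localize at $T_w$.
\end{lemma}
\begin{proof}
The transition maps are injective because $\fm$ is not Eisenstein. If $Q$ is definite, strong approximation shows that a fixed function factors through the reduced norm. It is therefore Eisenstein.

Let $Q$ be indefinite, put $\overline H=H_Q(U)_\fm/\varpi$, and choose an auxiliary place $t\ne w$. Let $i_t$ be the sum of the two degeneracy maps from $\overline H^2$ to level $U_0(t)=U^t\Gamma_0(t)$. It takes values in the cohomology of the special fibre at $t$. By the congruence relation, the restriction of $i_t(y',y)$ to the two components in (I) is
\[
(y'+\Phi_1y,\ \Phi_2y'+y).
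\]
Here $\Phi_1$ and $\Phi_2$ are the geometric Frobenius $\Phi$ multiplied by invertible central operators, and $\Phi_1\Phi_2=q_t\Phi^2/\det\Phi$, the determinant being taken on $V(-1)$.

The kernel of $i_t$ is $G_F$-stable, and its elements satisfy $y'=-\Phi_1y$. So $\Phi$ commutes with $G_F$ on the second projection of this kernel. If that projection were non-zero it would contain $\rb(-1)$, and $\rb(\Frob_t)$ would be scalar. Hence $i_t$ is injective.

Suppose that $\overline H$ has non-zero $\SL_2(F_w)$-fixed vectors. They contain a copy of $\rb(-1)$, and hence a vector $y\ne0$ with $\Phi_1\Phi_2y=y$. The class $i_t(-\Phi_1y,y)$ is non-zero and vanishes on both components. By \eqref{e:van1} it is a fixed vector in $M_{Qt}(U)/\varpi$. This contradicts the definite case.
\end{proof}

Let $M=M_Q(U)$ and $M_0=M_Q(\overline U)$. The two maximal compact subgroups containing $\Gamma_0(v)$ generate a group containing $\SL_2(F_v)$. So the lemma and its dual show that the degeneracy maps give exact sequences
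\begin{equation}\label{e:ih}
0\to M_0^2\xrightarrow{\,i\,}M\to M_{e_v}\to0,\qquad 0\to M^{e_v}\to M\xrightarrow{\,j\,}M_0^2\to0.
\end{equation}
The operator $x_v=\UU_v^2-S_v$ kills the $v$-new forms, so $x_v=iuj$ for an endomorphism $u$ of $M_0^2$. On $M_0^2$, both $x_v$ and $ji$ are $2\times2$ matrices of Hecke operators with determinant a unit multiple of $T_v^2-(q_v+1)^2S_v$. This element is invertible on $M_0[1/p]$, because the local components of cusp forms are generic. Hence $u$ is an automorphism, and
\begin{equation}\label{e:old}
x_vM=i(M_0^2)=M^{1-e_v}.
\end{equation}
For $v\mid p$, these deductions also allow smooth coefficients away from $v$.

\begin{proposition}\label{geom}
Let $v$ be admissible and $M=M_Q(U)$.
\begin{enumerate}
\item If $Q$ is indefinite, then $N_v(V\otimes M)$ is saturated in $V\otimes M$ and isomorphic to $M_{Qv}(U)$.
\item If $Q$ is definite, there is an exact sequence
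\[
0\to M_{e_v}\xrightarrow{\ \iota\ }V\otimes M_{Qv}(U)\to M^{e_v}\to0,
\]
and $N_v$ is the composite of the surjection, the inclusion $M^{e_v}\subseteq M_{e_v}$, and $\iota$.
\end{enumerate}
The maps commute with all Hecke operators away from $v$, and with $\UU_v$.
\end{proposition}
\begin{proof}
Suppose $v\nmid p$, and localize \eqref{e:van1} and \eqref{e:van2}. In case (I) the groups $H^0$ and $H^2$ of $\widetilde X$ vanish and its $H^1$ is torsion free, which gives (1). In case (II) its $H^1$ vanishes, and the two outer maps are $i$ and $j$ up to signs. So (2) follows from \eqref{e:ih}.

Suppose $v\mid p$, and let $\mathcal G$ be the dual graph. The uniformization of the Jacobian exhibits $H^1(\mathcal G,\OO)$ as a saturated submodule of its Tate module, and $H_1(\mathcal G,\OO)$ as a quotient. The monodromy pairing is the restriction of the standard pairing on edges \cite[Exp.~IX]{SGA7}. It is also the valuation of the period lattice \cite[Ch.~III]{FC}. On the purely toric isogeny factor, the Tate module is the Kummer extension defined by this lattice, so the pairing induces $N_v$ up to sign. On the factor with good reduction both operators vanish. The preceding argument therefore applies.

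Finally, $\UU_v$ acts on $v$-new forms through an element of $\TT[1/p]$.
\end{proof}

\section{Comparison of congruence modules}

\subsection{Level lowering for Hecke modules}
\begin{theorem}\label{LL}
If $v$ is admissible and $M=M_Q(U)$, then $M^{e_v}=\fa_vM$. Equivalently, $j$ induces an isomorphism $M/\fa_vM\cong M_0^2$.
\end{theorem}

Fix an auxiliary place $t$, with eigenvalues $\alpha$ and $q_t\alpha$. Let $\TT'$ be the localization of $\TT[\UU_t]$ at $(\fm,\UU_t-\alpha)$. In this subsection a prime denotes this localization.

The matrix $\rho(\Frob_t)-\UU_t$ has determinant zero and is residually non-zero. Its image is therefore a free direct summand of rank one of $V\otimes\TT'$. On each $t$-new form this line is the kernel and the image of $N_t$, while $N_t=0$ on $t$-old forms. In a suitable basis we thus have
\[
N_t=\begin{pmatrix}0&b\\0&0\end{pmatrix},\qquad b\in\TT'.
\]
Put $x=x_t$. Both $b$ and $x$ lie in the maximal ideal of $\TT'$. In $\TT'[1/p]$ they generate the same ideals as $e_t$ and $1-e_t$, respectively.

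Call an $\OO$-free $\TT'$-module $X$ \emph{$t$-exact} if $X[b]=xX$ and $X[x]=bX$. This says that a periodic complex is acyclic. So if two terms of a short exact sequence of $\OO$-free modules are $t$-exact, the third is too. For $t$-exact $X$, the quotients $X/x\cong bX$ and $X/b\cong xX$ are $\OO$-free. By the snake lemma, reduction modulo $x$ or $b$ preserves short exact sequences of $t$-exact modules.

\begin{lemma}\label{texact}
For any $Q$ not containing $t$, the module $A=M_Q(U_0(t))'$ is $t$-exact, and $A/x\cong M_{Qt}(U)'$. As a $\TT$-module, $A/b$ is a sum of one or two copies of $M_Q(U)$.
\end{lemma}
\begin{proof}
By \eqref{e:old} we have $A[b]=xA$, so $A/x=A_{e_t}\cong bA$. If $Q$ is indefinite, Proposition \ref{geom}(1) says that $bA$ is saturated and isomorphic to $M_{Qt}(U)'$. Comparing ranks gives $bA=A[x]$. If $Q$ is definite, Proposition \ref{geom}(2) identifies $A^{e_t}\subseteq A_{e_t}$ with $\im N_t\subseteq\ker N_t$, that is, with $bM_{Qt}(U)'\subseteq M_{Qt}(U)'$. Again $A[x]=bA$.

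Finally, $A/b\cong xA$ is the localized module of old forms. Before localization this module is
\[
M_Q(U)\otimes_\TT\TT[\UU_t]/(\UU_t^2-\tr\rho(\Frob_t)\,\UU_t+q_tS_t),
\]
where the second factor is a quotient of the polynomial ring. Its localization is free of rank one or two over $\TT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LL}]
Write $e=e_v$, $N=N_v$ and $\fa=\fa_v$. For an $\OO$-free Hecke module $X$ we have $\fa X\subseteq X^e$; put $K(X)=X^e/\fa X$. Let $A=M_Q(U_0(t))'$ and $\overline A=A/x$.

Lemma \ref{texact} applies at the levels $U$ and $\overline U$. By \eqref{e:ih}, the modules $A^e$ and $A_e$ are therefore $t$-exact, and their formation commutes with reduction modulo $x$ and modulo $b$. In particular
\[
K(A)/x=K(\overline A),\qquad K(A)/b=K(A/b).
\]
If $K(\overline A)=0$, then $K(A)=0$ by Nakayama's lemma, and so $K(M)=0$ by Lemma \ref{texact}. Since $\overline A\cong M_{Qt}(U)'$, the theorem for indefinite $Q$ follows from the theorem for the definite set $Qt$.

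Assume that $Q$ is definite. We show that $K(\overline A)=0$. Put $C=M_{Qvt}(U)'$. The three terms in Proposition \ref{geom}(2), taken at level $U_0(t)$ and localized, are $t$-exact. Reduction modulo $x$ gives
\[
0\to\overline A_e\to V\otimes C\to\overline A^e\to0,
\]
with $N$ induced by the inclusion $\overline A^e\subseteq\overline A_e$. Thus, on $V\otimes C$,
\begin{equation}\label{e:hom}
\ker N/\im N\cong\overline A_e/\overline A^e.
\end{equation}

On the other hand, Proposition \ref{geom}(1) for $Qt$ gives $C\cong N(V\otimes\overline A)=N(V\otimes\overline A_e)$. Use the determinant to identify the first factor of $V\otimes C$ with the dual of $V$. Then $V\otimes C$ becomes the module of matrices $NX$ with $X\in\mathrm M_2(\overline A_e)$. Since $\tr N=0$, the monodromy acts by right multiplication by $-N$. Since $\det N=0$, we have
\[
NXN=\tr(NX)\,N.
\]
The image of the monodromy therefore consists of the matrices $aN$ with $a\in\fa\overline A_e$. Its kernel contains $aN$ for every $a\in\overline A_e$, and $a\mapsto aN$ is injective on $\overline A_e$. By \eqref{e:hom},
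\[
\len(\overline A_e/\overline A^e)\ \ge\ \len(\overline A_e/\fa\overline A_e).
\]
These lengths are finite, and $\fa\overline A_e=\fa\overline A\subseteq\overline A^e$. Hence $\fa\overline A=\overline A^e$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Put $M=M_Q(U)$, $B=M_{Qv}(U)$, $e=e_\ff$ and $c=c_v$. On $V_e\cong\OO^2$, the operator $N_v$ has kernel a saturated line $l$ and image $\varpi^cl$.

If $Q$ is indefinite, Proposition \ref{geom}(1) identifies $B_e$ with $l\otimes\varpi^cM_e$. By saturation it identifies $B^e$ with $l\otimes M^e$.

If $Q$ is definite, Proposition \ref{geom}(2) gives
\[
\iota\big((M^{e_v})_e\big)=\varpi^cl\otimes B_e,\qquad \iota\big((M_{e_v})^e\big)=l\otimes B^e.
\]
By Theorem \ref{LL}, $(M^{e_v})_e=\varpi^cM_e$. The theorem also applies to $M^*$, with the same ideal $\fa_v$, because $\rho^\vee(1)$ is a twist of $\rho$ by a character unramified at $v$. The dual of $(M_{e_v})^e$ is $((M^*)^{e_v})_e=\varpi^c(M^*)_e$. Hence $(M_{e_v})^e=\varpi^{-c}M^e$.

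In both cases the pair $B^e\subseteq B_e$ is isomorphic to the pair $M^e\subseteq\varpi^cM_e$. As $M_e$ has rank $r$, both assertions follow. \qed

\section{Galois deformation theory and endomorphism rings}

In this section we assume the hypotheses of Theorem \ref{B}.

\subsection{Level structure}\label{s:level}
Let $U^\ff_w$ be $\Gamma_0(w^{\ord_w\fn})$ if the nebentypus is unramified at $w$, and $\Gamma_1(w^{\ord_w\fn})$ otherwise. Let $\TT^Q$ be generated at level $U^\ff$ by all $T_w,S_w$ with $w\nmid\fn$ and all $\UU_w$ with $w\mid\fn$, and localized at the maximal ideal of $\ff$. Let $M_Q$ be the corresponding localization of $M_Q(U^\ff)$. By newform theory, $M_Q[1/p]$ is free of rank one over $\TT^Q[1/p]$.

By (a) and \cite[Lemma 4.11]{DDT}, there is a place $a\nmid p\fn$ of large norm such that $q_a\not\equiv1\bmod p$ and the eigenvalues of $\rb(\Frob_a)$ do not have ratio $q_a^{\pm1}$. Every lift of $\rb$ is unramified at $a$, and the composite $ji$ at $a$ is invertible. So the module at the small level $U^\ff\cap\Gamma_1^1(a)$ is $M_Q^2$. We apply the earlier results, and all duality statements, at this level.

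Let $C$ be the $p$-Sylow subgroup of the ray class group through which the centre acts. It acts freely at small level, so $M_Q$ is free over $\OO[C]$ (see \cite[\S2]{MS}). Let $\psi$ be the Teichm\"uller lift of the residual nebentypus. The coinvariants $M_Q^\psi=(M_Q)_C$ are isomorphic to the module of forms with central character $\psi$. All lifts below have determinant $\epsilon\psi$.

Let $a_w$ be the eigenvalue of $T_w$ or $\UU_w$ on $\ff$. We divide the places $w\mid p\fn$ into four sets.
\begin{itemize}
\item $\Sigma_{\rm ord}$ consists of the places where $a_w$ is a unit and $\psi$ is unramified. If $w\mid\fn$, the forms in $M_\varnothing^\psi$ have level $\Gamma_0(w)$. If $w\nmid\fn$, we let $\UU_w$ be the unit root of $X^2-T_wX+q_wS_w$.
\item $\Sigma_{\rm ss}$ consists of the other places above $p$.
\item $\Sigma_{\rm ps}$ consists of the $w\nmid p$ where $a_w$ is a unit and $\psi$ is ramified. Here all forms in $M_\varnothing^\psi$ are minimally ramified principal series.
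\item $\Sigma_\square$ consists of the $w\nmid p$ where $a_w=0$. The Swan conductor is invariant under reduction. It follows that each form of character $\psi$ congruent to $\ff$ contributes exactly one line at $w$, spanned in the Kirillov model by the characteristic function of $\OO_w^\times$.
\end{itemize}
In particular $M_Q^\psi[1/p]$ is already cyclic under the good Hecke operators and the $\UU_w$ with $w\in\Sigma_{\rm ord}$.

\subsection{Local deformation rings}
Put $d_w=[F_w:\QQ_p]$ if $w\mid p$, and $d_w=0$ otherwise. For each $w\mid p\fn$ we define a framed deformation ring $R_w$, a non-zero \emph{minimal} quotient $R_w^0=R_w/J_w$, and an element $g_w\in R_w[J_w]$. Both rings will be Cohen--Macaulay and $\OO$-flat of relative dimension $d_w+3$. The dualizing module $\omega_w$ of $R_w$ will satisfy
\begin{equation}\label{e:link}
g_w\colon\ \omega_w/J_w\omega_w\xrightarrow{\ \sim\ }\omega_w[J_w]=\omega_{R_w^0}.
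\end{equation}
When we set $R_w^0=R_w$, we take $g_w=1$.

\subsubsection{Places in $\Sigma_{\rm ord}$}
The construction is the same for $w\mid p$ and $w\nmid p$; compare \cite{Sno}. Put $d=d_w$ and $\Lambda=\OO[[\UU_w-a_w]]$. Let $\chi$ be the unramified character with $\chi(\Frob_w)=\UU_w$. Put $\xi=\epsilon\psi\chi^{-2}$ and $x=\UU_w^2-\psi(\Frob_w)$. The functor $B\mapsto Z^1(G_w,B(\xi))$ on $\Lambda$-modules of finite length is represented by a finitely generated module $P$.

The valuation of a cocycle is Frobenius invariant, so it lies in $B[x]$. The Kummer class of a uniformizer and inflation-restriction show that $\val\colon Z^1(G_w,B(\xi))\to B[x]$ is onto. Local duality and the Euler characteristic formula give
\[
|Z^1(G_w,B(\xi))|=|B|^{d+1}\,|B/x|.
\]
The kernel of $\val$ is thus a left exact functor of order $|B|^{d+1}$, and so is exact. Therefore
\[
P\cong\Lambda^{d+1}\oplus\Lambda/x,
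\]
where the last coordinate is $\val$.

Let $Y\to\PP^1_\Lambda$ classify a line $l$ together with a representation that has the form $\chi\otimes\left(\begin{smallmatrix}\xi&c\\0&1\end{smallmatrix}\right)$ in a basis adapted to $l$. Locally on $\PP^1$ it is $\Spec\Sym P$. The charts are glued by scaling, as for $\OO(-2)$, and by adding coboundaries. The valuation of $c$ defines a section $b$ of $\OO_Y(-2)$. Thus $Y$ is the hypersurface $xb=0$ in a torsor $\widetilde Y$ under the vector bundle $\OO(-2)^{d+2}$ on $\PP^1_\Lambda$. Put
\[
Y^{\rm f}=\{b=0\},\qquad Y^{\rm st}=\{x=0\},\qquad \cA=H^0(Y,\OO_Y).
\]
If $x$ is a unit, $Y^{\rm st}$ is empty and is to be ignored. Let $\fa\subseteq\cA$ be generated by the entries of the image of $\nu_w$, that is, by $b\cdot H^0(\PP^1,\OO(2))$.

\begin{lemma}\label{local}
Let $Y'$ be one of $Y$, $Y^{\rm f}$, $Y^{\rm st}$.
\begin{enumerate}
\item The ring $\cA$ is generated over $\Lambda$ by the matrix entries of the universal representation. For $n\ge0$, the sheaf $\OO_{Y'}(n)$ has no higher cohomology, and its sections are generated over $\cA$ by $H^0(\PP^1,\OO(n))$.
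\item The rings $H^0(Y',\OO_{Y'})$ are $\cA$, $\cA/\fa$, $\cA/x$. They are Cohen--Macaulay and $\OO$-flat of relative dimension $d+3$. Their dualizing modules are the sections of $\omega_{Y'}$, which is $\OO(2d)$, $\OO(2d)$, $\OO(2d+2)$ respectively.
\item We have $\omega_\cA[x]=\fa\,\omega_\cA$ and $\omega_\cA[\fa]=x\,\omega_\cA$.
\item The map $Y'\to\Spec H^0(Y',\OO_{Y'})$ is projective. Its fibres are points, except over scalar representations, where they are projective lines. The scalar locus has codimension at least two in $Y^{\rm f}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The direct image of $\OO_Y$ on $\PP^1$ is filtered by degree, with graded pieces $\Sym^mP\otimes\OO(2m)$. The same holds for $Y'$, with a quotient of $P$. This gives the vanishing. It also shows that the associated graded module of sections is generated by $P\otimes H^0(\OO(2))$ and $H^0(\OO(n))$. The matrix entries of $\sigma\in G_w$ have degree at most one, and their symbols span $c(\sigma)\otimes H^0(\OO(2))$. The values $c(\sigma)$ of the universal cocycle generate $P$, so (1) follows.

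Consequently $Y'$ is closed in $\PP^1_\cA$. The line $l$ contains the image of $\sigma-\chi(\sigma)$ for every $\sigma$, so it is unique unless the representation is scalar. On the scalar locus of $Y^{\rm f}$ we have $c=0$ and $\xi=1$, which gives codimension at least $d+2$. This proves (4).

Now take sections in the exact sequences
\begin{gather*}
0\to\OO_{Y^{\rm st}}(n+2)\xrightarrow{\,b\,}\OO_Y(n)\to\OO_{Y^{\rm f}}(n)\to0,\\
0\to\OO_{Y^{\rm f}}(n)\xrightarrow{\,x\,}\OO_Y(n)\to\OO_{Y^{\rm st}}(n)\to0.
\end{gather*}
For $n=0$, part (1) identifies the three rings. Since $\omega_{\widetilde Y}=\OO(2d+2)$, adjunction gives the stated sheaves $\omega_{Y'}$. By Grothendieck duality, $R\Gamma(Y',\omega_{Y'})$ is a dualizing complex for $H^0(Y',\OO_{Y'})$. It lies in one degree, which proves (2). The case $n=2d$ gives (3).
\end{proof}

Let $\widehat\cA$ be the completion of $\cA$ at $\rb|_{G_w}$. We distinguish three cases.
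\begin{itemize}
\item If $w\nmid\fn$, put $R_w=R_w^0=\widehat\cA/\fa$.
\item If $w\mid\fn$ and $\fa\widehat\cA=\widehat\cA$, put $R_w=R_w^0=\widehat\cA=\widehat\cA/x$.
\item Otherwise put $R_w=\widehat\cA$, $J_w=\fa\widehat\cA$ and $g_w=x$. Then \eqref{e:link} is Lemma \ref{local}(3).
\end{itemize}
We let $Y_w^0$ be $Y^{\rm st}$ in the second case and $Y^{\rm f}$ in the other two.

After a choice of basis, the pair $(\rho|_{G_w},\UU_w)$ defines a map from $R_w$ to the Hecke algebra. By Lemma \ref{local}(1) this can be checked after inverting $p$. For Steinberg forms, and for ordinary forms when $w\mid p$, local-global compatibility supplies the line $l$. For $w\nmid p$, the ring classifying unramified representations together with a root $\UU_w$ of the Frobenius polynomial is a domain, and $Y^{\rm f}$ maps onto its spectrum. This ring is therefore $\cA/\fa$, which covers the old forms.

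\subsubsection{Places in $\Sigma_{\rm ss}$}
Let $R_w=R_w^0$ be the reduced $\OO$-flat ring of non-ordinary Barsotti--Tate lifts. Kisin \cite[\S\S2.2, 2.4]{Kis} constructs a projective $\OO$-flat scheme over it, with the same generic fibre, which parametrizes finite flat models. Up to formally smooth factors, its completed local rings are those of the Deligne--Pappas local model. The finite flat models in question are connected with connected dual. Since $e(w/p)\le p-1$, such a model is unique \cite[\S3.3]{Ray}. Kisin's morphism is therefore injective on Artinian points. It is thus a closed immersion, and so an isomorphism onto $\Spec R_w$. We recall from \cite[Th\'eor\`eme 2.2]{DP} that the local model is a flat local complete intersection with smooth generic fibre, whose special fibre is smooth in codimension one.

\subsubsection{The remaining places}
Here $R_w^0$ is the ring of minimally ramified lifts, a power series ring in three variables \cite[\S2.4.4]{CHT}. For $w\in\Sigma_{\rm ps}$ put $R_w=R_w^0$. For $w\in\Sigma_\square$ let $R_w$ be the unrestricted lifting ring, a flat complete intersection \cite[Proposition 4.6]{BKM2}. Both rings are Gorenstein, so $R_w[J_w]$ is free of rank one over $R_w^0$. Any generator $g_w$ satisfies \eqref{e:link}.

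Let $y$ be an $\OO$-point of $R_w^0$ coming from a cusp form. We claim that
\begin{equation}\label{e:euler}
y(g_w)\ \text{ divides }\ E_w(y):=\det\big(1-q_w\Frob_w\mid(\ad^0\rho_y)^{I_w}\big)\ne0.
\end{equation}
The non-vanishing is genericity. Minimality makes $(\ad^0\rho_y\otimes E/\OO)^{I_w}$ divisible, so by local duality $H^2(G_w,\ad^0\rho_y)$ has length $\ord_\varpi E_w(y)$. This is also the length of the torsion in the cotangent module of $R_w$ at $y$, which has rank three. As $R_w^0$ is formally smooth, this torsion is $J_w\otimes_y\OO$. Hence $y(\operatorname{Fitt}J_w)=(E_w(y))$. Since $\operatorname{Fitt}J_w\subseteq R_w[J_w]=(g_w)$, the claim follows.

\subsection{Passage to minimal level}
Put $g=\prod_wg_w$. Let $e^0\in\TT[1/p]$ be the idempotent of the forms that factor through every $R_w^0$. On each Hecke module $g=ge^0$, because $g_wJ_w=0$.

\begin{proposition}\label{sat}
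Let $M=M_\varnothing^\psi$. Then $gM=M^{e^0}$, and this module is non-zero. The equality also holds after adding Iwahori level, with any character of $p$-power order, at Taylor--Wiles places.
\end{proposition}
\begin{proof}
Let $g'$ be obtained from $ge^0$ by replacing $g_w$ with $E_w$ for each $w\in\Sigma_\square$. We show that $M^{e^0}\subseteq g'M$. This suffices for the equality: we then have $gM\subseteq M^{e^0}\subseteq g'M$, and by \eqref{e:euler} the determinant of $g$ on $M_{e^0}$ divides that of $g'$.

We treat the places one at a time. At $w\in\Sigma_{\rm ord}$ with $g_w=x$, the proof of \eqref{e:old} factors $g_w$ as a surjection onto a module of old forms followed by a saturated injection.

Next let $w\in\Sigma_\square$, with $\rb|_{G_w}$ reducible. Let $\theta$ be a character of $\OO_w^\times$ of conductor $w^n$, $n\ge1$. The operator $\sum_u\theta(u)\left(\begin{smallmatrix}1&u\varpi_w^{-n}\\0&1\end{smallmatrix}\right)$ multiplies Kirillov functions supported on $\OO_w^\times$ by $\theta^{-1}$ and by a Gauss sum, which is a $p$-adic unit. So twisting does not change $M$. After a twist of order prime to $p$ on $\OO_w^\times$, we may assume that $\rb|_{G_w}$ has an unramified constituent. Let $w^m$ be its conductor. The forms that are minimal at $w$ are then those of level $\Gamma_1(w^m)$. With $\eta=\mathrm{diag}(\varpi_w^{-1},1)$, they map to $M$ by
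\[
\gamma=1-q_w^{-1}\eta T_w+q_w^{-1}\eta^2S_w\quad(m=0),\qquad \gamma=1-q_w^{-1}\eta\UU_w\quad(m>0).
\]
A vector $f$ killed by $\gamma$ modulo $\varpi$ is fixed by $\left(\begin{smallmatrix}1&\varpi_w^{-1}\OO_w\\0&1\end{smallmatrix}\right)$. If $m=0$, then $f=0$ by Lemma \ref{ihara}. If $m>0$, then $\eta^{-1}f$ has level $w^{m-1}$, less than the conductor of $\rb$, and again $f=0$. So $\gamma$ is a saturated injection. Its adjoint $\gamma^t$ for the Hecke-equivariant pairings is therefore onto. The standard local computation shows that $\gamma^t\gamma$ is $E_w$ times a unit (\cite[\S2.2]{Wil}, \cite[Proposition 1.4]{DFG}). Hence $\gamma\gamma^t$ is, up to a unit, $E_w$ times the projector onto the forms minimal at $w$.

Composing these factorizations, we reduce to a module of forms that is minimal at all the places treated so far; call it $M$ again. At the remaining places of $\Sigma_\square$, the representation $\rb|_{G_w}$ is irreducible. All its lifts are minimal and $E_w$ is a unit, unless $\rb|_{I_w}$ is reducible and $q_w\equiv-1\bmod p$. At these vexing places $E_w=q_w+1$, and we use types, as in \cite{CDT}.

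Let $G$, $K$ and $Z$ be the products over the vexing places of $\GL_2(F_w)$, $\GL_2(\OO_w)$ and $F_w^\times$. All minimal forms have the same supercuspidal component $\operatorname{c-Ind}_{KZ}^G\sigma$. Here $\dim\sigma$ is a product of factors $q_w-1$ and $q_w$, so it is prime to $p$. This representation has irreducible reduction \cite{Vig}. Its finitely generated lattices are therefore all homothetic to the one induced from a lattice in $\sigma$.

Take non-zero $f\in M^{e^0}$ and $f'\in(M^*)^{e^0}$. Identify $\OO[G]f$ and $\OO[G]f'$ with the inductions of dual lattices in $\sigma$ and $\sigma^\vee$. On them the global pairing, normalized to be the integral pairing at level $K$, is $\kappa$ times the natural pairing for some $\kappa\in E$. The number $\kappa\dim\sigma$ is the pairing of two integral forms of level $K$ with dual coefficients, so $\kappa\in\OO$. The pairing between $M$ and $M^*$ is the pairing above multiplied by the index of the level in $K$ modulo the centre. This index is divisible by $\prod(q_w+1)$. As $M_{e^0}$ is dual to $(M^*)^{e^0}$, we get $M^{e^0}\subseteq\prod(q_w+1)M_{e^0}$, as required.

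It remains to find a minimal form. At each $w\in\Sigma_{\rm ord}$ with $g_w=x$ we have $\fa_w\subseteq\fm$. Theorem \ref{LL} and Nakayama's lemma remove $w$ from the level while preserving the other residual eigenvalues. Freeness over $\OO[C]$ lets us keep the character $\psi$. At $w\in\Sigma_\square$ we then use Carayol's argument \cite{Car89}: by exactness in $L$, the type of a form at $w$ may be replaced by any representation of $\GL_2(\OO_w)$ whose reduction contains all its residual constituents. We can thus replace the characters defining the type by their Teichm\"uller lifts. If the type is cuspidal and $\rb|_{G_w}$ is reducible, its reduction instead occurs in a twist of the Steinberg representation. We obtain a form that is either minimal at $w$ or has a twist of level $\Gamma_0(w)$. In the second case it is minimal unless the twist of $\rb$ is unramified at $w$, and then Theorem \ref{LL}, applied to a global twist, finishes the argument.
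\end{proof}

\subsection{Patching}
Say that a module $X$ \emph{covers} $X'$ if there is a surjection $X^n\to X'$ for some $n$.

We apply Taylor--Wiles--Kisin patching \cite[\S3]{Kis}, keeping track of the pairings as in \cite[\S4]{Man}. It uses (a) and the dimensions of the rings $R_w$. It gives a map of rings of equal dimension
\[
S_\infty=\OO[[y_1,\dots,y_s]]\longrightarrow R_\infty=\Big(\widehat{\bigotimes}_{w\mid p\fn}R_w\Big)[[z_1,\dots,z_h]]
\]
and an $R_\infty$-module $M_\infty$ with the following properties. It is finite free over $S_\infty$, it is isomorphic to its $S_\infty$-dual as an $R_\infty$-module, and $M_\infty/(y)=M_\varnothing^\psi$. The image of $R_\infty$ in $\End(M_\varnothing^\psi)$ is generated by the good Hecke operators and the $\UU_w$ with $w\in\Sigma_{\rm ord}$.

Let $\omega$ be the dualizing module of the Cohen--Macaulay ring $R_\infty$. On modules that are finite free over $S_\infty$, the $S_\infty$-dual agrees with $\Hom_{R_\infty}(-,\omega)$. Put $J=\sum J_wR_\infty$ and $R^0=R_\infty/J$.

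\begin{lemma}\label{purity}
The ring $R^0$ is a normal domain. Every self-dual maximal Cohen--Macaulay $R^0$-module $X$ of rank one covers $\omega_{R^0}$.
\end{lemma}
\begin{proof}
Let $\pi\colon\mathcal Y\to\Spec R^0$ be the fibre product of the base changes of the schemes $Y_w^0$, for $w\in\Sigma_{\rm ord}$. Each $Y_w^0$ is smooth over $\Lambda$ or $\OO$. So the singularities of $\mathcal Y$ come from a product of Deligne--Pappas models. Thus $\mathcal Y$ is a local complete intersection with regular generic fibre, and its special fibre is regular in codimension one. In particular $\mathcal Y$ is regular in codimension two.

By Lemma \ref{local} and the K\"unneth formula, $H^0(\mathcal Y,\OO_{\mathcal Y})=R^0$, so $R^0$ is normal. Moreover $\pi$ is an isomorphism outside a closed subset of $\mathcal Y$ of codimension at least two, and its reduced closed fibre is a product of projective lines. Put $\mathcal N=\bigotimes_w\OO(d_w)$. Then $\mathcal N^2\cong\omega_{\mathcal Y}$. Indeed, when $Y_w^0=Y^{\rm st}$ the representation $\rb|_{G_w}$ is not scalar, so $\OO(1)$ becomes trivial on $\mathcal Y$.

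The module $X'=H^0(\mathcal Y,\mathcal N)$ is reflexive of rank one. By Lemma \ref{local}(1), multiplication $X'\otimes X'\to\omega_{R^0}$ is onto. It therefore suffices to show that $X\cong X'$.

Both $2[X]$ and $2[X']$ equal $[\omega_{R^0}]$ in the class group. So $[X]-[X']$ is the line bundle attached to a $\mu_2$-torsor on an open subset of $\mathcal Y$ whose complement has codimension at least two. This torsor is \'etale, as $p$ is odd. Purity holds for regular local rings of dimension at least two and for complete intersections of dimension at least three \cite[X, 3.4]{SGA2}. Hence the torsor extends to $\mathcal Y$. The closed fibre is geometrically simply connected, so by proper base change the torsor comes from $\Spec R^0$. Its line bundle is therefore trivial.
\end{proof}

\begin{proposition}\label{cover}
The module $M_\infty$ covers $\omega$.
\end{proposition}
\begin{proof}
The module $M_\infty$ is patched from modules $M_n$ that are free over group rings $\OO[\Delta_n]$ and have coinvariants $M_\varnothing^\psi$. By Proposition \ref{sat}, the specialization of $M_n/g$ at each character of $\Delta_n$ is torsion free. So every generic rank of $M_n/g$ equals its minimal number of generators. Since $\OO[\Delta_n]$ is reduced and local, $M_n/g$ is free over it. Hence $M_\infty/g$ and $gM_\infty$ are free over $S_\infty$.

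Dualizing $M_\infty\twoheadrightarrow gM_\infty\hookrightarrow M_\infty$ shows that $gM_\infty$ is self-dual. It is killed by $J$, so it is a maximal Cohen--Macaulay $R^0$-module. Its quotient by $(y)$ is $gM_\varnothing^\psi$, which is non-zero and becomes cyclic after inverting $p$. Thus it has rank one. By Lemma \ref{purity} and \eqref{e:link}, there is a surjection $(gM_\infty)^n\to\omega_{R^0}=g\omega$.

We have $\operatorname{Ext}^1_{R_\infty}(M_\infty/g,\omega)=0$, because $M_\infty/g$ is zero or maximal Cohen--Macaulay. So the surjection extends to a map $\phi\colon M_\infty^n\to\omega$ with $g\im\phi=g\omega$. By \eqref{e:link} the kernel of $g$ on $\omega$ is $J\omega$. Hence $\im\phi+J\omega=\omega$, and Nakayama's lemma shows that $\phi$ is onto.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
By Proposition \ref{cover}, $M_\infty$ is faithful, so $R_\infty$ is finite over $S_\infty$. Put $R^Q_\infty=R_\infty/(x_v:v\in Q)$ and $\fa_Q=\prod_{v\in Q}\fa_v$. By Lemma \ref{local}, $R_\infty^Q$ is Cohen--Macaulay of the same dimension as $S_\infty$, hence free over $S_\infty$. Its dualizing module is the submodule $\fa_Q\omega$ of $\omega$. Therefore $R^Q=R_\infty^Q/(y)$ is finite free over $\OO$, and
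\begin{equation}\label{e:dual}
(R^Q)^*=\fa_Q\,(R^\varnothing)^*.
\end{equation}
The Jacquet--Langlands correspondence makes $M_Q^\psi$ an $R^Q$-module.

For $v\in\cS\setminus Q$, Proposition \ref{geom} gives a Hecke-equivariant map from a power of $M_{Qv}$ to $M_Q$ with image $\fa_vM_Q$. In case (1) we use the two coordinate projections of $V\otimes M_Q$. In case (2) we use the surjection onto $M_Q^{e_v}$ and Theorem \ref{LL}. The same holds after taking $C$-coinvariants. So if $M_Q^\psi$ covers a module $X$, then $M_{Qv}^\psi$ covers $\fa_vX$. Now $M_\varnothing^\psi$ covers $(R^\varnothing)^*$ by Proposition \ref{cover}. By induction and \eqref{e:dual}, $M_Q^\psi$ covers $(R^Q)^*$.

The module $(R^Q)^*/\varpi$ is faithful over $R^Q/\varpi$. Hence
\[
R^Q/\varpi\longrightarrow\End_k(M_Q^\psi/\varpi)=\End_{\OO[C]}(M_Q)\otimes_{\OO[C]}k
\]
is injective. Since $M_Q^\psi[1/p]$ is cyclic, $R^Q$ and $M_Q^\psi$ have the same rank. Lift a basis of $R^Q$ to $\TT^Q$. The lifts span a free $\OO[C]$-direct summand of $\End_{\OO[C]}(M_Q)$, which lies in $\TT^Q$ and has the same $\OO$-rank as $M_Q$. This is also the rank of $\End_{\TT^Q}(M_Q)$. The summand is saturated, so it equals both $\TT^Q$ and $\End_{\TT^Q}(M_Q)$.

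It follows that $\varpi^ne_\ff$ preserves $M_Q$ if and only if it lies in $\TT^Q$. So the cyclic modules $\Psi(M_Q)$ and $\Psi(\TT^Q)$ are isomorphic. The formula in \eqref{e:main} is Theorem \ref{A} at level $U^\ff\cap\Gamma_1^1(a)$, where $r=2$ and the relevant module is $M_Q^2$. \qed

\begin{proof}[Proof of Corollary \ref{C}]
Condition (b) is clear. If $p=5$, then $F(\zeta_5)/F$ is cyclic of degree four, and $\mathrm{PGL}_2(\mathbb F_5)$ has no such quotient. Suppose that $\rb|_{G_{F(\zeta_p)}}$ is absolutely reducible. Then $\rb$ is induced from the quadratic subfield of $F(\zeta_p)$, which is ramified at each $w\mid p$. The projective image of $I_w$ is tame, hence cyclic, and contains a reflection. So it has order two. By Fontaine--Laffaille theory, a generator of tame inertia has eigenvalue ratio $\zeta^m$, where $\zeta$ has order $q_w\pm1$ and $m=\sum_{0\le i<d_w}\pm p^i$. Since $|m|\le(q_w-1)/4$, this ratio is not $-1$. This contradiction proves (a).
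\end{proof}

\begin{remark}
The proof shows that $\TT^Q$ is generated by the good Hecke operators and the $\UU_w$ with $w\in\Sigma_{\rm ord}$. We may omit $w\in Q$, since $\UU_w^2=S_w$ there. We may also omit the places where $\rb$ is ramified, by the relation $(\rho(\sigma)-\det\rho(\sigma))(\rho(\Frob_w)-\UU_w)=0$ for $\sigma\in I_w$. In the setting of \cite{Moa}, the operators that remain are the generators used there.
\end{remark}

\begin{remark}\label{r:gor}
Suppose that $\rb$ is scalar at a place $w\in\Sigma_{\rm ord}$ above $p$. The closed fibre in Lemma \ref{local}(4) is then $\PP^1_k$. Restriction to it shows that the local dualizing modules need at least $2d_w+1\ge3$ generators. Hence neither $R^Q$ nor $\TT^Q$ is Gorenstein, and the self-dual module $M_Q$ is not free, for any $Q$.
\end{remark}

\end{document}
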